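# Rapid Mixing of Determinant Quantum Monte Carlo via Stability, with Applications to the Hubbard Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that determinant quantum Monte Carlo (DQMC), the standard method for simulating interacting fermions, mixes in polynomial time for the attractive Hubbard model in a pairing field. The result holds on every graph, at every coupling and temperature, and the field may be inverse-polynomially small. For a fixed field, coupling and time step, the relaxation time is a constant number of sweeps. Without the field, the same chain can be exponentially slow.

As a consequence we obtain an FPRAS for the partition function, with or without a field, and classical polynomial-time algorithms for correlation functions and ground state energies. These also apply to the half-filled repulsive Hubbard model on bipartite graphs. In the proof, as in work of Chen, Liu and Vigoda, zero-freeness of a multivariate polynomial controls influences. We combine this with a Bochner identity, which makes the relaxation time linear in the inverse distance to the zeros.

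## 1 Introduction

The Hubbard model is the basic lattice model of interacting electrons, and estimating its partition function or ground state energy is a central task in computational physics. The task is QMA-hard in general [SV09, OIWF22]. In two important cases, however, the partition function can be written as a sum of nonnegative determinants. These are the attractive model and the repulsive model at half filling on a bipartite graph. DQMC [BSS81, Hir83, Hir85] samples the terms of this sum by a local Markov chain and has been in use for four decades.

Nonnegative weights do not guarantee an efficient algorithm [Has13], and DQMC is known in practice to lose ergodicity at strong coupling [SNS91]. To our knowledge, no polynomial bound on its mixing time was known at general coupling and temperature.

Chen, Liu and Vigoda [CLV24] showed how to derive rapid mixing from zero-freeness. They view influences as derivatives of a ratio of partition functions, and bound them by restricting a stable polynomial to a complex line. If the zeros are at distance $\delta$, this gives spectral independence [ALO20] with constant $O(1/\delta)$. The resulting mixing bounds are exponential in $1/\delta$, and the optimal ones need bounded degree. In DQMC every variable interacts with every other, and we must take $\delta$ inverse-polynomially small. Our influence bound resembles their first step, but our passage from influences to mixing is different.

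The chain we analyze is the *Glauber dynamics* for a distribution $\mu$ on $\{\pm1\}^N$. Each step resamples a uniformly random coordinate from its conditional distribution. The *relaxation time* is the inverse of the spectral gap. A *pinning* fixes the values of some coordinates.

### 1.1 Applications

Consider $n$ sites with fermion operators $c_{i\uparrow},c_{i\downarrow}$, and let $\hat n_{i\sigma}=c_{i\sigma}^\dagger c_{i\sigma}$. Given a Hermitian $n\times n$ matrix $T$, couplings $U_i\ge0$ and a pairing field $h\ge0$, the *attractive Hubbard Hamiltonian* is
$$H=K+V-h(\Delta+\Delta^\dagger),$$
where
$$K=\sum_{i,j}\big(T_{ij}c_{i\uparrow}^\dagger c_{j\uparrow}+\overline{T}_{ij}c_{i\downarrow}^\dagger c_{j\downarrow}\big),\qquad V=-\sum_iU_i\big(\hat n_{i\uparrow}-\tfrac12\big)\big(\hat n_{i\downarrow}-\tfrac12\big),\qquad \Delta=\sum_ic_{i\downarrow}c_{i\uparrow}.$$
The diagonal of $T$ contains arbitrary chemical potentials. The usual model has real $T$ and $h=0$. We write $U=\max_iU_i$ and $Z=\operatorname{Tr}e^{-\beta H}$.

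DQMC divides $[0,\beta]$ into $L$ steps of length $\tau=\beta/L$. With $\kappa=\tau h$, it replaces $e^{-\tau H}$ by
$$\mathcal T=e^{\kappa\Delta^\dagger}e^{-\tau K}e^{-\tau V}e^{\kappa\Delta}.$$
Define $\lambda_i\ge0$ by $\cosh\lambda_i=e^{\tau U_i/2}$. Hirsch's identity [Hir83], which can be checked on the four states of a site, is
$$e^{\tau U_i(\hat n_{i\uparrow}-\frac12)(\hat n_{i\downarrow}-\frac12)}=\tfrac12e^{-\tau U_i/4}\sum_{\sigma=\pm1}e^{\lambda_i\sigma(\hat n_{i\uparrow}+\hat n_{i\downarrow}-1)}.$$
It introduces $N=nL$ auxiliary spins $s=(s_{\ell i})$. Put
$$\mathcal T_\ell(s)=e^{\kappa\Delta^\dagger}e^{-\tau K}e^{\sum_i\lambda_is_{\ell i}(\hat n_{i\uparrow}+\hat n_{i\downarrow}-1)}e^{\kappa\Delta},\qquad w(s)=\operatorname{Tr}\big(\mathcal T_L(s)\cdots\mathcal T_1(s)\big).$$
Then
$$\mathcal T^L=2^{-N}e^{-\beta\sum_iU_i/4}\sum_{s\in\{\pm1\}^N}\mathcal T_L(s)\cdots\mathcal T_1(s).\tag{1}$$
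By the *DQMC chain* we mean the Glauber dynamics for $\mu(s)\propto w(s)$.

**Theorem 1.1 (Mixing of DQMC).** *Suppose $h>0$ and $\tau\max\{\|T\|,U,h\}\le1$, and let*
$$C=3+\frac{102\,U}{\tau h^2}.$$
*Then all weights $w(s)$ are positive. The DQMC chain has relaxation time at most $CN$ and mixing time $O(CN^2\log(2/\kappa))$. The same bounds hold under every pinning.*

The constant $C$ does not depend on the graph, the number of sites or the temperature. The field cannot be omitted.

**Proposition 1.2.** *If $n=1$, $T=0$, $h=0$ and $L$ is even, the DQMC chain has relaxation time at least $\frac12e^{\beta U/2}-1$.*

A field much smaller than $1/(\beta n)$ hardly changes the Gibbs state, so Theorem 1.1 also gives algorithms at $h=0$. In the next statements all parameters are rational, and polynomial dependence on their bit length is understood.

**Theorem 1.3 (Partition Function and Correlations).** *Let $h\ge0$, $\beta>0$, $\varepsilon\in(0,1)$ and $W=\max\{\|T\|,U,h,1/\beta\}$. In time $\mathrm{poly}(n,\beta W,1/\varepsilon)$, a classical randomized algorithm computes each of the following with probability at least $3/4$:*

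1. *the partition function $Z$, within relative error $\varepsilon$;*
2. *the expectation $\operatorname{Tr}(Oe^{-\beta H})/Z$, within additive error $\varepsilon$, where $O$ is any product of a fixed number of creation and annihilation operators.*

**Theorem 1.4 (Ground State Energy).** *Let $W=\max\{\|T\|,U,h,1\}$ and $\varepsilon\in(0,1)$. In time $\mathrm{poly}(n,W/\varepsilon)$, a classical randomized algorithm estimates the least eigenvalue of $H$ within additive error $\varepsilon$, with probability at least $3/4$. If $h=0$, the same holds for the least eigenvalue among states with exactly $k$ fermions of each spin, for any given $k$.*

**Corollary 1.5 (Repulsive Model at Half Filling).** *Suppose that the Hermitian matrix $T$ is supported on the edges of a bipartite graph, and let*
$$H_{\rm rep}=\sum_{\sigma}\sum_{i,j}T_{ij}c_{i\sigma}^\dagger c_{j\sigma}+\sum_iU_i\big(\hat n_{i\uparrow}-\tfrac12\big)\big(\hat n_{i\downarrow}-\tfrac12\big),\qquad U_i\ge0.$$
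*Then Theorem 1.3 holds for $H_{\rm rep}$. Its least eigenvalue among states with exactly $n$ fermions can be estimated as in Theorem 1.4.*

This includes the half-filled square lattice, with arbitrary magnetic fluxes. Section 6 extends the attractive case to spin–orbit coupling. We have not optimized the polynomials in Theorems 1.3 and 1.4.

### 1.2 Rapid Mixing via Stability

The results above come from a general criterion. Let $g$ be a real multi-affine polynomial in variables $x_{v,\sigma}$, where $v\in[N]$ and $\sigma\in\{\pm1\}$. For $s\in\{\pm1\}^N$, let $\mathbf 1_s$ be the point with $x_{v,s_v}=1$ and $x_{v,-s_v}=0$ for all $v$. We write $e_{v,\sigma}$ for the coordinate vectors.

**Definition 1.6.** For $\delta>0$, we call $g$ *stable with margin $\delta$* if $g(0)>0$ and:

- (a) for every $|\theta|<\pi/2$, we have $g(x)\ne0$ whenever all coordinates of $x$ lie in the half-plane $\{z:\operatorname{Re}(e^{i\theta}z)\ge0\}$;
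- (b) we have $g(\mathbf 1_s+ze_{v,-s_v})\ne0$ for all $s$, all $v$ and all $|z|<\delta$.

Taking $\theta=0$ shows that such a polynomial is positive on the nonnegative orthant.

**Theorem 1.7.** *Let $g$ be stable with margin $\delta$, let $p=\prod_vp_v$ be a product distribution on $\{\pm1\}^N$ with full support, and let $\mu(s)\propto p(s)g(\mathbf 1_s)$. Then the Glauber dynamics for $\mu$ has relaxation time at most $(1+1/\delta)N$. The same bound holds under every pinning.*

### 1.3 Relations with Previous Works

Deducing influence bounds from stability goes back to [AASV21] and was developed in [CLV24]. Those papers use the generating polynomial of $\mu$. We use a polynomial whose *values* are the weights, and bound its influences at every vertex of the cube.

The second half of our proof is the discrete Bochner method [BCDP06]. Our computation in Section 3.2 adapts the one that Chen and Liu [CL26] use for Hadamard products of measures with nonnegative curvature. That paper and [OAI26] give an FPRAS for common bases of two matroids. Chen and Liu also obtain an FPRAS for mixed discriminants, and algorithms for bipartite Quantum Max-Cut.

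At $h=0$, the trace of (1) is a mixed discriminant by Lemma 4.1. The partition function estimate in Theorem 1.3 can therefore also be derived from [CL26] in that case, although we have not seen this recorded. Their algorithm runs a different chain inside a convex program, and they do not analyze DQMC.

Earlier rigorous algorithms for interacting fermions at fixed low temperature need weak coupling; see [TZ25] for a quantum algorithm and [C+25] for a classical one. For quantum spin systems, there is an FPRAS for XY ferromagnets [BG17], and Lee–Yang theorems have led to efficient quantum algorithms [RT26, BGLW26]. A Lee–Yang theorem for interacting fermions was recently proved in [RMZT26].

The pairing field turns the weight $\det(DD^*)$ into $\det(DD^*+\kappa^2I)$. Lüscher and Palombi [LP08] proposed the same regularization as a practical device in lattice QCD. Here it also bounds the Monte Carlo estimators, whose variance can otherwise be infinite [SZ16].

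**Outline of Paper.** Section 3 proves Theorem 1.7, and Section 4 deduces Theorem 1.1. Section 5 gives the algorithms. Section 6 treats spin–orbit coupling. Two elementary estimates are proved in Appendix A.

## 2 Preliminaries

### 2.1 Glauber Dynamics

Let $\mu$ have full support on $\{\pm1\}^N$, and let $s^v$ be $s$ with coordinate $v$ flipped. The Dirichlet form of the Glauber dynamics is $\mathcal D(f)/N$, where
$$\mathcal D(f)=\sum_{\{s,s^v\}}\frac{\mu(s)\mu(s^v)}{\mu(s)+\mu(s^v)}\big(f(s^v)-f(s)\big)^2$$
and the sum is over the edges of the cube. If $\operatorname{Var}_\mu f\le C\,\mathcal D(f)$ for all $f$, the relaxation time is at most $CN$. The transition matrix is positive semidefinite, so the chain is then within total variation distance $\varepsilon$ of $\mu$ after $\lceil CN\log(1/(\varepsilon\mu_{\min}))\rceil$ steps [LP17].

### 2.2 Free Fermions

The following facts are standard; see [BSS81, AE08]. For fermion modes $\psi_1,\dots,\psi_m$ and $X\in\mathbb C^{m\times m}$, put $\widehat X=\sum_{a,b}X_{ab}\psi_a^\dagger\psi_b$. For an invertible matrix $P$, let $\Gamma(P)=\bigoplus_k\wedge^kP$, acting on Fock space. Then $\Gamma$ is multiplicative,
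$$e^{\widehat X}=\Gamma(e^X),\qquad\text{and}\qquad\operatorname{Tr}\Gamma(P)=\det(I+P).$$

Suppose this trace is nonzero, and let $\langle O\rangle_P=\operatorname{Tr}(O\Gamma(P))/\operatorname{Tr}\Gamma(P)$. Then $\langle\psi_a\psi_b^\dagger\rangle_P=((I+P)^{-1})_{ab}$ and $\langle\psi_a\psi_b\rangle_P=\langle\psi_a^\dagger\psi_b^\dagger\rangle_P=0$. By *Wick's theorem*, the expectation of a product of $k$ fermion operators is a signed sum, over pairings of the factors, of products of two-point functions. It vanishes for odd $k$.

### 2.3 Expected Characteristic Polynomials

**Theorem 2.1** ([MSS15, Theorem 4.1 and Corollary 4.4]). *If $a_1,\dots,a_m$ are independent, finitely supported random vectors in $\mathbb C^d$, then $\mathbb E\det(xI-\sum_ja_ja_j^*)$ has only real roots.*

## 3 Establishing Rapid Mixing via Stability

In this section we prove Theorem 1.7. Given $s$, write $\bar v=(v,-s_v)$ for the index of the variable at $v$ that vanishes at $\mathbf 1_s$. Define
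$$r_v(s)=\frac{g(\mathbf 1_s+e_{\bar v})}{g(\mathbf 1_s)}=1+\partial_{\bar v}\log g(\mathbf 1_s),\qquad\Psi_s(u,v)=\partial_{\bar u}\partial_{\bar v}\log g(\mathbf 1_s).$$
The entry $\Psi_s(u,v)$ is the influence of the variable $x_{\bar v}$ on the ratio $\partial_{\bar u}g/g$. Stability controls both the ratios and their influences.

**Lemma 3.1.** *For all $s$ and $v$ we have $1\le r_v(s)\le1+1/\delta$. Moreover, $\Psi_s$ is negative semidefinite.*

We next use the ratios as the rates of an auxiliary chain. Give the edge $\{s,s^v\}$ the conductance
$$c(s,v)=\mu(s)\,p_v(-s_v)\,r_v(s)\ \propto\ p(s)\,p_v(-s_v)\,g(\mathbf 1_s+e_{\bar v}).$$
Both variables at $v$ equal $1$ at the point $\mathbf 1_s+e_{\bar v}$, so $c(s,v)=c(s^v,v)$. Let
$$\mathcal E(f)=\sum_{\{s,s^v\}}c(s,v)\big(f(s^v)-f(s)\big)^2.$$

**Lemma 3.2.** *For every real function $f$, we have $\operatorname{Var}_\mu f\le\mathcal E(f)$.*

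*Proof of Theorem 1.7.* On each edge, the ratio of the coefficient in $\mathcal E$ to the coefficient in $\mathcal D$ is
$$c(s,v)\Big(\frac1{\mu(s)}+\frac1{\mu(s^v)}\Big)=p_v(-s_v)r_v(s)+p_v(s_v)r_v(s^v)\le1+\frac1\delta,$$
by Lemma 3.1. Lemma 3.2 now gives $\operatorname{Var}_\mu f\le(1+1/\delta)\mathcal D(f)$.

A pinning substitutes the values $0$ and $1$ for some variables of $g$. Both values lie in every half-plane of Definition 1.6, so the resulting polynomial is again stable with margin $\delta$. ∎

### 3.1 Bounding the Influences: Proof of Lemma 3.1

Since $g$ is multi-affine,
$$g(\mathbf 1_s+ze_{\bar v})=g(\mathbf 1_s)\big(1+z(r_v(s)-1)\big).$$
This is positive for all $z\ge0$, so $r_v(s)\ge1$. It has no zero with $|z|<\delta$, so $r_v(s)-1\le1/\delta$.

For the second claim we use the classical argument for hyperbolic polynomials [Går59]. Fix $y\in\mathbb R^N$ and restrict $g$ to a complex line:
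$$\varphi(z)=g\Big(\mathbf 1_s+z\sum_vy_ve_{\bar v}\Big).$$
If $z$ is not real, there is $|\theta|<\pi/2$ for which $e^{i\theta}z$ is purely imaginary. Each coordinate of the argument of $g$ is either $1$ or $zy_v$, and hence lies in the corresponding half-plane. Thus $\varphi(z)\ne0$.

It follows that the roots $z_j$ of $\varphi$ are real. They are nonzero because $\varphi(0)>0$. Therefore
$$y^{\mathsf T}\Psi_sy=(\log\varphi)''(0)=-\sum_jz_j^{-2}\le0.\qquad∎$$

### 3.2 From Influences to Variance: Proof of Lemma 3.2

Put $y_v(s)=p_v(-s_v)\big(f(s^v)-f(s)\big)$ and $\mathcal Lf=\sum_vr_vy_v$. The operator $\mathcal L$ generates an irreducible $\mu$-reversible chain with Dirichlet form $\mathcal E$. It suffices to prove
$$\mathbb E_\mu(\mathcal Lf)^2\ge\mathcal E(f)\quad\text{for all }f.\tag{2}$$
Indeed, applying (2) to eigenfunctions shows that every nonzero eigenvalue of $-\mathcal L$ is at least $1$.

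For $u\ne v$, let $r_{uv}(s)=g(\mathbf 1_s+e_{\bar u}+e_{\bar v})/g(\mathbf 1_s)$. Multi-affinity gives
$$r_ur_v=r_{uv}-\Psi_s(u,v),\qquad r_v^2=2r_v-1-\Psi_s(v,v).$$
Expanding the square and using Lemma 3.1, we obtain at every $s$
$$(\mathcal Lf)^2=\sum_{u\ne v}r_{uv}y_uy_v+\sum_v(2r_v-1)y_v^2-y^{\mathsf T}\Psi_sy\ \ge\ \sum_{u\ne v}r_{uv}y_uy_v+\sum_vr_vy_v^2.\tag{3}$$

Consider the first sum on the right. Fix $u\ne v$ and all other coordinates of $s$. The quantity
$$\mu(s)\,r_{uv}(s)\,p_u(-s_u)\,p_v(-s_v)$$
is positive and takes the same value at the four corners of the resulting square. If $f_{\pm\pm}$ are the values of $f$ at these corners, then
$$\sum_{\text{corners }s}\big(f(s^u)-f(s)\big)\big(f(s^v)-f(s)\big)=(f_{++}-f_{+-}-f_{-+}+f_{--})^2.$$
Hence $\mathbb E_\mu[r_{uv}y_uy_v]\ge0$.

In the expectation of the second sum, the two endpoints of an edge $\{s,s^v\}$ together contribute
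$$c(s,v)\big(p_v(-s_v)+p_v(s_v)\big)\big(f(s^v)-f(s)\big)^2=c(s,v)\big(f(s^v)-f(s)\big)^2.$$
This expectation is therefore $\mathcal E(f)$, and (2) follows from (3). ∎

## 4 Rapid Mixing of Determinant Quantum Monte Carlo

Throughout this section we assume the hypotheses of Theorem 1.1. Define
$$M_\ell=e^{-\tau T}\operatorname{diag}\big(e^{\lambda_is_{\ell i}}\big)_{i\le n},\qquad M=\bigoplus_{\ell=1}^LM_\ell.$$
Let $S$ be the unitary shift on $(\mathbb C^n)^L$ given by $(Su)_\ell=u_{\ell-1}$ for $\ell\ge2$ and $(Su)_1=-u_L$. Put $D_s=I-MS$. Our hypotheses imply
$$e^{\lambda_i}\le e^{1/2}+\sqrt{e-1}<3,\qquad\|M\|\le9,\qquad\|D_s\|\le10,\qquad\kappa\le1.\tag{4}$$

To include the pairing field, define
$$\mathbf M_\ell=\begin{pmatrix}I&\kappa I\\0&I\end{pmatrix}\begin{pmatrix}M_\ell&0\\0&(M_\ell^*)^{-1}\end{pmatrix}\begin{pmatrix}I&0\\\kappa I&I\end{pmatrix},\qquad P_s=\mathbf M_L\cdots\mathbf M_1.$$

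**Lemma 4.1.** *In the modes $\psi=(c_{1\uparrow},\dots,c_{n\uparrow},c_{1\downarrow}^\dagger,\dots,c_{n\downarrow}^\dagger)$, we have $\mathcal T_L(s)\cdots\mathcal T_1(s)=e^{-\beta\operatorname{tr}T}\,\Gamma(P_s)$. Moreover,*
$$w(s)=e^{-\sum_{\ell,i}\lambda_is_{\ell i}}\det(\kappa^2I+D_sD_s^*),\qquad\|(I+P_s)^{-1}\|\le10/\kappa.$$

The key observation is that each spin controls a single rank-one term of $D_sD_s^*$. Let $\Theta=\bigoplus_\ell e^{-\tau T}$, and let $b_v$ be the standard basis vector of $(\mathbb C^n)^L$ indexed by $v=(\ell,i)$. Set
$$a_{v,\sigma}=(S^*-e^{\lambda_i\sigma}\Theta)\,b_v.$$
The columns of $D_sS^*=S^*-M$ are the vectors $a_{v,s_v}$. Hence $\det(\kappa^2I+D_sD_s^*)=g(\mathbf 1_s)$, where
$$g(x)=\det X(x),\qquad X(x)=\kappa^2I+\sum_{v,\sigma}x_{v,\sigma}\,a_{v,\sigma}a_{v,\sigma}^*.$$

**Lemma 4.2.** *The polynomial $g$ is stable with margin $\delta$, where $1/\delta=2+102\,U/(\tau h^2)$.*

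*Proof of Theorem 1.1.* By Lemma 4.1, $w(s)>0$ and $\mu(s)\propto p(s)g(\mathbf 1_s)$, with $p_{(\ell,i)}(\sigma)=e^{-\lambda_i\sigma}/(2\cosh\lambda_i)$. Lemma 4.2 and Theorem 1.7 give the bound on the relaxation time.

By (4), $p_v(\sigma)\ge1/10$ and $\kappa^{2N}\le g(\mathbf 1_s)\le101^N$. Thus $\mu_{\min}\ge(\kappa^2/1010)^N$, and the same lower bound holds after pinning. The mixing time bound follows from Section 2.1. ∎

### 4.1 The Determinant Formula: Proof of Lemma 4.1

In the modes $\psi$, the operators $K-\operatorname{tr}T$, $\Delta^\dagger$ and $\Delta$ have the form $\widehat X$ with $X$ equal to
$$\begin{pmatrix}T&0\\0&-T\end{pmatrix},\qquad\begin{pmatrix}0&I\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&0\\I&0\end{pmatrix},$$
respectively. Also, $\hat n_{i\uparrow}+\hat n_{i\downarrow}-1=\psi_i^\dagger\psi_i-\psi_{n+i}^\dagger\psi_{n+i}$. Hence $\mathcal T_\ell(s)=e^{-\tau\operatorname{tr}T}\,\Gamma(\mathbf M_\ell)$. This proves the first claim and shows that
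$$w(s)=e^{-\beta\operatorname{tr}T}\det(I+P_s).$$

Regard $\mathbf M=\bigoplus_\ell\mathbf M_\ell$ and $\mathbf S=S\oplus S$ as operators on $(\mathbb C^n)^L\oplus(\mathbb C^n)^L$. Eliminating the time steps $1,\dots,L-1$ shows that $\det(I-\mathbf M\mathbf S)=\det(I+P_s)$. It also shows that $(I+P_s)^{-1}$ is the diagonal block of $(I-\mathbf M\mathbf S)^{-1}$ at time $L$. Direct multiplication gives
$$F\,(I-\mathbf M\mathbf S)=\mathbf D,\qquad\text{where}\quad F=\begin{pmatrix}I&-\kappa I\\0&-S^*M^*\end{pmatrix},\quad\mathbf D=\begin{pmatrix}D_s&-\kappa I\\\kappa I&D_s^*\end{pmatrix}.\tag{5}$$

The lower blocks of $\mathbf D$ commute, so $\det\mathbf D=\det(\kappa^2I+D_sD_s^*)$. The identity $\det(I-zS)=(1+z^L)^n$ gives $\det(-S^*)=1$, and so
$$\det F=\det M^*=e^{-\beta\operatorname{tr}T}e^{\sum_{\ell,i}\lambda_is_{\ell i}}.$$
Taking determinants in (5) proves the formula for $w(s)$.

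Finally, $\mathbf D\mathbf D^*=(\kappa^2I+D_sD_s^*)\oplus(\kappa^2I+D_s^*D_s)$, so $\|\mathbf D^{-1}\|\le1/\kappa$. By (4), $\|F\|\le10$. The last claim follows from $(I-\mathbf M\mathbf S)^{-1}=\mathbf D^{-1}F$. ∎

### 4.2 The Zero-Free Region: Proof of Lemma 4.2

The polynomial $g$ is real and multi-affine, because each variable multiplies a Hermitian matrix of rank at most one. Clearly $g(0)>0$.

Suppose $|\theta|<\pi/2$ and $\operatorname{Re}(e^{i\theta}x_{v,\sigma})\ge0$ for all $v,\sigma$. The Hermitian part of $e^{i\theta}X(x)$ is then at least $\kappa^2\cos\theta\,I$, so $X(x)$ is invertible. This proves (a).

For (b), fix $s$ and $v=(\ell,i)$. Write $R=X(\mathbf 1_s)^{-1}$, $a=a_{v,s_v}$ and $a'=a_{v,-s_v}$. Then
$$g(\mathbf 1_s+ze_{v,-s_v})=g(\mathbf 1_s)\big(1+z\,a'^*Ra'\big).$$
We have $R^{-1}\succeq aa^*$, so $a^*Ra\le1$. We also have $\|R\|\le\kappa^{-2}$ and
$$\|a'-a\|^2\le4e^2\sinh^2\lambda_i=4e^2(e^{\tau U_i}-1)\le4e^2(e-1)\,\tau U\le51\,\tau U.$$
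Therefore
$$a'^*Ra'\le2a^*Ra+2\kappa^{-2}\|a'-a\|^2\le2+\frac{102\,U}{\tau h^2}=\frac1\delta.\qquad∎$$

## 5 Algorithms for the Hubbard Model

### 5.1 Partition Functions and Correlations

We run the chain at a slightly larger field. The next lemma, proved in Appendix A, controls this change together with the discretization error. Here $\|\cdot\|_1$ is the trace norm.

**Lemma 5.1.** *In the setting of Theorem 1.3, let*
$$L=\Big\lceil\frac{2500(\beta nW)^2}{\varepsilon}\Big\rceil,\qquad h'=h+\frac{\varepsilon}{40\beta n},$$
*and define $\mathcal T$ with $\kappa=\tau h'$. Then $\|\mathcal T^L-e^{-\beta H}\|_1\le\varepsilon Z/8$.*

*Proof of Theorem 1.3.* With these parameters, Theorem 1.1 applies at field $h'$. The quantities $N$, $1/\kappa$ and $C$ are all polynomial in $n$, $\beta W$ and $1/\varepsilon$. Each step of the chain requires two $N\times N$ determinants. The eigenvalues of the matrices involved lie in $[\kappa^2,101]$, so polynomially many bits of precision suffice. We can thus sample from $\mu$ under any pinning, to any inverse-polynomial accuracy, in polynomial time.

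For the first item we use the standard reduction from counting to sampling [JVV86]. Pin the spins one at a time, each to the value that is more frequent in a batch of samples. With high probability every chosen value has conditional probability at least $1/3$. Estimate each of these probabilities within relative error $\varepsilon/(10N)$. Their product estimates $\mu(s^*)$ for the final configuration $s^*$, and $\sum_sw(s)=w(s^*)/\mu(s^*)$. By (1) this gives $\operatorname{Tr}\mathcal T^L$, which is within relative error $\varepsilon/8$ of $Z$ by Lemma 5.1.

For the second item, let $O$ be a product of $k$ fermion operators, so that $\|O\|\le1$. Lemma 5.1 gives
$$\left|\frac{\operatorname{Tr}(O\mathcal T^L)}{\operatorname{Tr}\mathcal T^L}-\frac{\operatorname{Tr}(Oe^{-\beta H})}{Z}\right|\le\frac{2\varepsilon}{7}.$$
By (1) and Lemma 4.1, the first ratio equals $\mathbb E_{s\sim\mu}\langle O\rangle_{P_s}$. Wick's theorem computes $\langle O\rangle_{P_s}$ from $(I+P_s)^{-1}$ and bounds its modulus by $(11k/\kappa)^{k/2}$. For fixed $k$, polynomially many samples therefore suffice. ∎

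### 5.2 Ground State Energies

For $h=0$, let $E(k)$ be the least eigenvalue of $H$ among states with $k$ fermions of each spin. The first part of the next lemma is a form of Lieb's spin reflection positivity [Lie89]. The second part is another consequence of stability.

**Lemma 5.2.** *Suppose $h=0$. The least eigenvalue of $H$ is $\min_kE(k)$, and the sequence $E(0),\dots,E(n)$ is convex.*

*Proof of Theorem 1.4.* Fock space has dimension $4^n$, so $-\beta^{-1}\log Z$ is within $\beta^{-1}n\log4$ of the least eigenvalue. The first claim follows from Theorem 1.3 with $\beta=4n/\varepsilon$.

Now let $h=0$, and replace $T$ by $T-\frac\nu2I$. By Lemma 5.2, the least eigenvalue becomes $\Phi(\nu)=\min_j(E(j)-\nu j)$. Convexity gives
$$E(k)=\max_{|\nu|\le2\|H\|}\big(\Phi(\nu)+\nu k\big).$$
The function being maximized is $n$-Lipschitz, and $\|H\|\le3nW$. It suffices to estimate $\Phi$ on a grid of spacing $\varepsilon/(2n)$, amplifying the success probability by taking medians. ∎

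*Proof of Corollary 1.5.* Let $\epsilon_i=\pm1$ indicate the side of site $i$. The substitution $c_{i\downarrow}\mapsto\epsilon_ic_{i\downarrow}^\dagger$ is implemented by a unitary. It negates $\hat n_{i\downarrow}-\frac12$, and it sends $T_{ij}c_{i\downarrow}^\dagger c_{j\downarrow}$ to $\overline T_{ji}c_{j\downarrow}^\dagger c_{i\downarrow}$. It therefore maps $H_{\rm rep}$ to $H$ with $h=0$, and products of fermion operators to signed products of the same length.

States with $n$ fermions are mapped to states with equally many fermions of each spin. The claims follow from Theorems 1.3 and 1.4 and Lemma 5.2. ∎

*Proof of Lemma 5.2.* The sector with $j$ up spins and $k$ down spins is $\wedge^j\mathbb C^n\otimes\wedge^k\mathbb C^n$. Let $B=M_L\cdots M_1$, with $s$ drawn from the product distribution $p$ of Section 4. By (1), on this sector
$$\mathcal T^L=\gamma\;\mathbb E_p\big[\wedge^jB\otimes\wedge^k\overline B\big],\tag{6}$$
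where $\gamma>0$ does not depend on $j$ or $k$. Also, $\mathcal T^L\to e^{-\beta H}$ as $L\to\infty$.

Let $Z_{jk}$ be the trace of $e^{-\beta H}$ on the sector. Taking traces in (6) and applying Cauchy–Schwarz gives $Z_{jk}^2\le Z_{jj}Z_{kk}$ in the limit. Letting $\beta\to\infty$ proves the first claim.

For convexity, let $\Omega_k=\sum_{|A|=k}e_A\otimes e_A$, where the $e_A$ form the standard basis of $\wedge^k\mathbb C^n$. Put $f_k=\langle\Omega_k,e^{-\beta H}\Omega_k\rangle$. By (6),
$$f_k=\lim_{L\to\infty}\gamma\,\mathbb E_p\|\wedge^kB\|_F^2.$$
Since $\|\Omega_k\|^2=\binom nk$ and $|\operatorname{tr}\wedge^kB|^2\le\binom nk\|\wedge^kB\|_F^2$, we get
$$\tbinom nk^{-1}e^{-\beta E(k)}\le\tbinom nk^{-1}Z_{kk}\le f_k\le\tbinom nke^{-\beta E(k)}.$$
It is thus enough to prove $f_k^2\ge f_{k-1}f_{k+1}$ and let $\beta\to\infty$. By Newton's inequalities, this follows if
$$q(x)=\mathbb E_p\det(I+xB^*B)=\sum_kx^k\,\mathbb E_p\|\wedge^kB\|_F^2$$
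has only real roots.

For $t>0$, let $Y_t$ be the matrix of the Hermitian form
$$\|u_L\|^2+t\sum_{\ell=1}^L\|u_{\ell-1}-M_\ell^*u_\ell\|^2,\qquad u_0,\dots,u_L\in\mathbb C^n.$$
The $i$th coordinate of $u_{\ell-1}-M_\ell^*u_\ell$ involves only the spin $s_{\ell i}$. Hence $Y_t$ is a sum of independent positive semidefinite matrices of rank one. Conjugating by $Q^{-1/2}$ in Theorem 2.1 shows that $\mathbb E_p\det(xQ+Y_t)$ is real-rooted for every fixed $Q\succ0$. The same holds in the limit where $Q$ tends to the projection $\Pi$ onto $u_0$, since the constant term $\mathbb E_p\det Y_t$ is positive.

Make the triangular change of variables $y_L=u_L$ and $y_{\ell-1}=\sqrt t\,(u_{\ell-1}-M_\ell^*u_\ell)$. The form becomes $\|y\|^2$, and
$$u_0=B^*y_L+t^{-1/2}\sum_{\ell=0}^{L-1}M_1^*\cdots M_\ell^*\,y_\ell.$$
Consequently $t^{-nL}\det(x\Pi+Y_t)\to\det(I+xB^*B)$ as $t\to\infty$. Thus $q$ is a nonzero limit of real-rooted polynomials, and is real-rooted. ∎

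## 6 Spin–Orbit Coupling

The weights are known to be nonnegative for any hopping that is invariant under time reversal [WZ05]. Theorem 1.7 also covers this case, with a Pfaffian in place of the determinant. Let $J$ denote a direct sum of copies of $\begin{pmatrix}0&1\\-1&0\end{pmatrix}$, each acting on a spin index.

**Theorem 6.1.** *Let $K=\sum_{a,b}T_{ab}c_a^\dagger c_b$, where $a,b\in[n]\times\{\uparrow,\downarrow\}$ and $T$ is Hermitian with $J\overline TJ^{-1}=T$. Then Theorems 1.1 and 1.3 and the first claim of Theorem 1.4 hold for this $K$.*

*Proof.* We use the trace formula for paired fermions [Kli14]. Let $\chi=(c,Jc^\dagger)$ be the column of $4n$ operators. If $Q_1,\dots,Q_m$ are traceless quadratic operators with $[Q_j,\chi]=-X_j\chi$, then
$$\big(\operatorname{Tr}e^{Q_1}\cdots e^{Q_m}\big)^2=\det\big(I+e^{X_1}\cdots e^{X_m}\big).$$
When this is nonzero, Wick's theorem holds, and the two-point functions $\langle\chi_a\chi_b^\dagger\rangle$ are the entries of $(I+e^{X_1}\cdots e^{X_m})^{-1}$.

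The operators $K-\frac12\operatorname{tr}T$, $\Delta^\dagger$ and $\Delta$ correspond to the three matrices at the start of Section 4.1, now with blocks of size $2n$. Define $M_\ell$, $D_s$ and $P_s$ as before, with each factor $e^{\lambda_is_{\ell i}}$ acting on both spin states of site $i$. Identity (5) gives $\|(I+P_s)^{-1}\|\le10/\kappa$ and
$$w(s)^2=e^{-2\sum_{\ell,i}\lambda_is_{\ell i}}\det(\kappa^2I+D_sD_s^*)>0.$$
Scaling $T$ and $\lambda$ to zero changes $w(s)$ continuously into $\operatorname{Tr}(e^{\kappa\Delta^\dagger}e^{\kappa\Delta})^L>0$. Hence $w(s)$ is the positive square root.

Each $a_{v,\sigma}$ now has two columns. The matrix $Y=a_{v,\sigma}a_{v,\sigma}^*$ satisfies $J\overline YJ^{-1}=Y$, so $YJ$ is skew-symmetric. Define
$$g(x)=\operatorname{Pf}(X(x)J)/\operatorname{Pf}(J).$$
Then $g^2=\det X$ has degree at most two in each variable, so $g$ is multi-affine. By continuity $g$ is positive on the nonnegative orthant, and so its coefficients are real. Again $\mu(s)\propto p(s)g(\mathbf 1_s)$.

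The proof of Lemma 4.2 gives condition (a) unchanged. It also bounds the operator norm of the $2\times2$ matrix $a'^*Ra'$ by $1/\delta$. Since
$$g(\mathbf 1_s+ze_{v,-s_v})^2=g(\mathbf 1_s)^2\det(I+z\,a'^*Ra'),$$
condition (b) follows. The bounds on $\mu_{\min}$ and $\|K\|$ are as before, so the remaining arguments apply as written. ∎

## 7 Future Directions

Our method does not cover all fermion models with nonnegative weights. The main example is the spinless model with nearest-neighbor repulsion on a bipartite graph [HC14]. There each auxiliary spin controls a term of rank two, and we have no multi-affine stable polynomial that represents the weights. We also do not know whether the mixing time in Theorem 1.1 is $O(N\log N)$ for fixed $\tau$, $U$ and $h$, or whether the relaxation time stays $O(N)$ as $\tau\to0$.

## A Proofs of Technical Lemmas

*Proof of Lemma 5.1.* Write $\mathcal T=e^{-\tau H}(I+E)$. Then $I+E=e^{X_1}\cdots e^{X_5}$, where the exponents are $\tau H$, $\kappa\Delta^\dagger$, $-\tau K$, $-\tau V$ and $\kappa\Delta$. We have $\|K\|\le2nW$, $\|V\|\le nW/4$, $\|\Delta\|\le n$ and $h'\le2W$. Hence
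$$x:=\sum_j\|X_j\|\le11\,\tau nW\le1.$$
The exponents sum to $\tau(h'-h)(\Delta+\Delta^\dagger)$, which has norm at most $\varepsilon/(20L)$. Expanding the exponentials gives
$$\|E\|\le\frac{\varepsilon}{20L}+(e^x-1-x)\le\frac{\varepsilon}{20L}+\frac{121(\beta nW)^2}{L^2}\le\frac{\varepsilon}{10L}.$$

Now expand $\big(e^{-\tau H}(I+E)\big)^L$. The Schatten $L$-norm of $e^{-\tau H}$ is $Z^{1/L}$. By Hölder's inequality, a term containing $j$ factors $E$ has trace norm at most $Z\|E\|^j$. Therefore
$$\|\mathcal T^L-e^{-\beta H}\|_1\le\big((1+\|E\|)^L-1\big)Z\le(e^{\varepsilon/10}-1)Z\le\varepsilon Z/8.\qquad∎$$

*Proof of Proposition 1.2.* Let $m=\sum_\ell s_{\ell1}$. Summing over the four states of the site gives $w(s)=2+2\cosh(\lambda_1m)$, and so $\sum_sw(s)=2^{L+1}(1+e^{\beta U/2})$. Hence
$$\rho:=\mu(m=0)\le2e^{-\beta U/2}.$$
The function $\operatorname{sgn}m$ has variance $1-\rho$. It changes only along edges with an endpoint in $\{m=0\}$, and then by $1$, so its Dirichlet form under the chain is at most $\rho$. The relaxation time is therefore at least $(1-\rho)/\rho\ge\frac12e^{\beta U/2}-1$. ∎
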